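\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\vv}{\mathbf v}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cQ}{\mathcal Q}

\begin{document}

\title[Sharp well-posedness for a tumor growth model]{Non-uniqueness and sharp well-posedness for a mixture model of tumor growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finite-energy weak solutions of the unforced Cahn-Hilliard-Hele-Shaw system in a 3D box are not unique. A continuum of solutions issues from a single datum which is bounded, smooth away from one point, and arbitrarily close to a constant in $H^s$ for any given $s<3/2$. These solutions are smooth for positive time and satisfy the energy equality. For data in $H^{3/2}$ we prove local well-posedness, with uniqueness among all weak solutions. Thus $3/2$ is the exact Sobolev threshold.
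\end{abstract}

\maketitle

\section{Introduction}

Mixture models describe a solid tumor and its host tissue by one order parameter, so that the tumor boundary becomes a thin transition layer \cite{WLFC}. When proliferation is neglected and the physical constants are normalized, the basic model is the Cahn-Hilliard-Hele-Shaw system
\begin{equation}\label{sys}
\left\{
\begin{aligned}
&\phi_t+\vv\cdot\nabla\phi=\Delta\mu,\qquad \mu=f(\phi)-\Delta\phi,\\
&\vv=-\nabla P+\mu\nabla\phi,\qquad \nabla\cdot\vv=0 .
\end{aligned}
\right.
\end{equation}
Here $\phi$ is the order parameter, $\mu$ the chemical potential, $\vv$ the velocity and $P$ the pressure, and $f=F'$ with $F(\phi)=\frac14(\phi^2-1)^2$. The same equations describe binary flow in a Hele-Shaw cell \cite{LLG}. We work in the box $\Omega=[0,L_1]\times[0,L_2]\times[0,L_3]$ with
\begin{equation}\label{bc}
\phi(\cdot,0)=\phi^0,\qquad \vv\cdot\mathbf n=\nabla\phi\cdot\mathbf n=\nabla\mu\cdot\mathbf n=0\ \text{ on }\partial\Omega .
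\end{equation}

Lowengrub, Titi and Zhao \cite{LTZ} proved that this problem is well posed for $\phi^0\in H^2$, globally in 2D and locally in 3D. They also obtained global 3D solutions near constants outside the spinodal region. Wang and Zhang \cite{WZ} treated variable viscosity for periodic data in $H^s$, with $s>5/2$ in 3D, and gave blow-up criteria. Long-time behavior and eventual regularity are studied in \cite{WW}. Feng and Wise \cite{FW} constructed global weak solutions for $H^1$ data. They proved uniqueness under extra assumptions, which in 3D include $\vv,\nabla\mu\in L^4(0,T;L^2)$. In 2D weak solutions are unique, by Giorgini, Grasselli and Wu \cite{GGW} for the logarithmic potential and by Giorgini \cite{G} for the polynomial one. To our knowledge their uniqueness in 3D has remained open.

As noted in \cite{WZ}, the principal part of \eqref{sys} is invariant under $\phi\mapsto\phi(\lambda x,\lambda^4t)$. In 3D the invariant Sobolev exponent is $3/2$, which lies between the energy space and the space used in \cite{LTZ}. Our first goal is to lower the assumption of \cite{LTZ} to $H^{3/2}$. Our second and main goal is to show that uniqueness fails below this exponent, and in particular in the energy class.

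We write $\|\cdot\|$ for the $L^2$ norm. The spaces $H^s$ and weak solutions are defined in Section 2. For existence and uniqueness we have

\begin{theorem}[3D Local existence in $H^{3/2}$]\label{t1}
For every $\phi^0\in H^{3/2}$ there are $T^*>0$ and a weak solution $\phi\in C([0,T^*];H^{3/2})\cap L^2(0,T^*;H^{7/2})$ of \eqref{sys}--\eqref{bc}. It is smooth for $t>0$ and satisfies the energy equality. The time $T^*$ is uniform on a neighborhood of $\phi^0$, on which the solution is a Lipschitz function of the datum.
\end{theorem}

\begin{theorem}[3D Uniqueness in $H^{3/2}$]\label{t2}
Every weak solution with datum $\phi^0\in H^{3/2}$ agrees with the solution of Theorem \ref{t1} as long as both are defined.
\end{theorem}

The main result is the following. Let $x_0$ be the center of $\Omega$.

\begin{theorem}[3D Non-uniqueness below $H^{3/2}$]\label{t3}
Let $m\in\R$, $s_0<3/2$, $\epsilon>0$ and $0<T<\infty$. There is a datum $\phi^0$, belonging to $H^s$ for all $s<3/2$, such that
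\[
\|\phi^0-m\|_{H^{s_0}}<\epsilon,\qquad |\nabla^j\phi^0(x)|\le C_j|x-x_0|^{-j}\quad(j\ge0),
\]
for which \eqref{sys}--\eqref{bc} has weak solutions $\phi^\kappa$, $\kappa\in[-1,1]$, on $[0,T]$ with these properties:
\begin{enumerate}
\item each $\phi^\kappa$ is bounded, is smooth for $t>0$, belongs to $C([0,T];H^s)$ for all $s<3/2$, and satisfies the energy equality;
\item if $\kappa\ne\kappa'$, then $\phi^\kappa(t)\ne\phi^{\kappa'}(t)$ for all sufficiently small $t>0$.
\end{enumerate}
If $m^2>1/3$, the solutions can be taken smooth for all $t>0$.
\end{theorem}

\begin{corollary}[Sharp threshold]
Let $s\ge1$. Every datum in $H^s$ has a unique weak solution on some time interval if and only if $s\ge3/2$.
\end{corollary}

\begin{remark}
We do not decide whether smooth 3D data can develop singularities in finite time. The data in Theorem \ref{t3} are singular at one point from the outset.
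\end{remark}

Theorems \ref{t1} and \ref{t2} follow the classical method of Fujita and Kato \cite{FK} and a relative energy estimate. For Theorem \ref{t3} we use the principle of Jia and \v Sver\'ak \cite{JS} that instability of a scale-critical solution as $t\to0$ produces non-uniqueness. For the Navier-Stokes equations this was realized with a force in \cite{ABC}, and without a force by computer assistance in \cite{HWY}; see also \cite{CIJP,HQSZ}. Data made of widely separated scales were used to prove non-uniqueness in \cite{CP}. No result of these papers is used below, and our proof involves no computation by machine.

The task is to find an unstable unforced solution. Radial functions generate no velocity, so every radial solution of $\Phi_t+\Delta^2\Phi=0$ solves the principal part of \eqref{sys} exactly. We build such a solution from nested thin shells, and we follow the adjoint linearized equation backward in time, from large scales to small ones. At each scale one oscillating shell, the \emph{amplifier}, increases the adjoint solution by an arbitrarily large power of its amplitude. The mechanism is an analogue of the tearing instability of plasma physics \cite{FKR}, and we capture it by an explicit Chetaev functional. A second shell, the \emph{emitter}, ensures that the amplified signal reaches the next scale through the pressure. The resulting growth is then transferred to the nonlinear problem in the manner of Henry's instability theorem \cite[\S5.1]{H}.

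Section 2 fixes the setting, and Section 3 proves Theorems \ref{t1} and \ref{t2}. Section 4 sets up the linearized problem. Sections 5 and 6 treat the two shells, and Section 7 combines them. Theorem \ref{t3} is proved in Section 8.

\section{Preliminaries and functional setting}

We extend functions on $\Omega$ to a torus by even reflection, and $H^s$ denotes the resulting periodic Sobolev space. For $0\le s<3/2$ this is the usual $H^s(\Omega)$, and $H^2$ is the space of data in \cite{LTZ}. Let $\PP$ be the Helmholtz-Leray projection, on the torus or on $\R^3$ according to context. Since $f(\phi)\nabla\phi$ is a gradient, $\vv=-\PP(\Delta\phi\nabla\phi)$, and the problem becomes
\begin{equation}\label{eq}
\phi_t+\Delta^2\phi=\cG(\phi):=\nabla\phi\cdot\PP(\Delta\phi\nabla\phi)+\Delta f(\phi).
\end{equation}
The energy is $E(\phi)=\int_\Omega(\frac12|\nabla\phi|^2+F(\phi))\,dx$. We use the Sobolev inequalities
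\begin{gather}
\|w\|_{L^\infty}+\|\nabla w\|_{L^3}\le C\|w\|_{H^1}^{3/4}\|w\|_{H^3}^{1/4},\label{sob}\\
\|\nabla w_1\cdot\PP(\Delta w_2\nabla w_3)\|\le C\|w_1\|_{H^2}\|w_2\|_{H^3}\|w_3\|_{H^2}.\label{tri}
\end{gather}

\begin{lemma}\label{l21}
Equation \eqref{eq} is locally well posed in $H^3$. A solution continues as long as its $H^3$ norm is bounded, and it is smooth after the initial time. If $m^2>1/3$, all data sufficiently close to $m$ in $H^3$ give global solutions.
\end{lemma}

\begin{proof}
For $k\ge0$ the map $\cG:H^{k+3}\to H^k$ is Lipschitz on bounded sets. The first two assertions therefore follow from Duhamel's formula. For the last, let $\bar\phi$ be the conserved mean, so that $f'(\bar\phi)>0$. The operator $-\Delta^2+f'(\bar\phi)\Delta$ is exponentially stable on functions of mean zero, and the rest of $\cG$ is quadratically small from $H^3$ to $L^2$.
\end{proof}

\begin{definition}
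A weak solution on $[0,T]$ is a function $\phi\in C_w([0,T];H^1)\cap L^2(0,T;H^3)$, with $\phi(0)=\phi^0$ and $\vv\in L^2(0,T;L^2)$, which satisfies \eqref{eq} in distributions and
\begin{equation}\label{en}
E(\phi(t))+\int_0^t\big(\|\nabla\mu\|^2+\|\vv\|^2\big)\,d\tau\le E(\phi^0),\qquad 0\le t\le T.
\end{equation}
\end{definition}

A solution that is smooth for $t>0$ and continuous in $H^1$ at $t=0$ satisfies \eqref{en} with equality.

\section{Local existence and uniqueness in $H^{3/2}$}

{\bf Step 1. Existence.} Let $X=L^8(0,T;H^2)\cap L^{8/3}(0,T;H^3)$ with $T\le1$. By interpolation, $X$ contains $X_1=C([0,T];H^{3/2})\cap L^2(0,T;H^{7/2})$. If $w_t+\Delta^2w=h$, the $H^{3/2}$ energy estimate and the bound $|(h,w)_{H^{3/2}}|\le C\|h\|\|w\|_{H^3}$ give
\[
\|w\|_{X_1}\le C\big(\|w(0)\|_{H^{3/2}}+\|h\|_{L^{8/5}L^2}\big).
\]
By \eqref{tri} and the algebra property of $H^2$,
\[
\|\cG(\phi)-\cG(\tilde\phi)\|_{L^{8/5}L^2}\le C\big(T^{1/2}+\|\phi\|_X^2+\|\tilde\phi\|_X^2\big)\|\phi-\tilde\phi\|_X .
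\]
Since $\|e^{-t\Delta^2}\phi^0\|_X\to0$ as $T\to0$, the contraction principle gives a solution in $X_1$, with the stated dependence on $\phi^0$.

For almost every $t'$ we have $\phi(t')\in H^3$. By the last estimate, the solution of Lemma \ref{l21} starting from $\phi(t')$ equals $\phi$ while it exists. Along it,
\[
\frac d{dt}\|\phi\|_{H^2}^2\le C\big(1+\|\phi\|_{H^3}^2\|\phi\|_{H^2}^2\big)\|\phi\|_{H^2}^2 ,
\]
and the coefficient is integrable because $\phi\in X$. So the $H^2$ norm stays bounded. Then $\|\cG(\phi)\|\le C(1+\|\phi\|_{H^3})$, and Duhamel's formula bounds the $H^3$ norm. Hence $\phi$ is smooth for $t>0$, which proves Theorem \ref{t1}.

{\bf Step 2. Uniqueness.} Let $\tilde\phi$ be a weak solution with the same datum. Put $w=\tilde\phi-\phi$, which has mean zero, and $\mathbf u=\tilde\vv-\vv$. By \eqref{sob}, $\phi,\tilde\phi\in L^8L^\infty$. Also $\|\vv\|\le C\|\phi\|_{H^3}\|\phi\|_{H^{3/2}}\in L^{8/3}(0,T)$. Therefore
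\[
\tilde\phi_t\in L^{8/5}H^{-1},\quad \Delta\phi,\ f(\tilde\phi)\in L^{8/3}H^1,\qquad \phi_t\in L^2H^{-1},\quad \Delta\tilde\phi\in L^2H^1 .
\]
By Fourier truncation, these bounds justify differentiating $(\nabla\phi,\nabla\tilde\phi)$ and $\int F(\tilde\phi)$ in time. Subtracting the identity for $\int F(\tilde\phi)$ from \eqref{en} gives, as an inequality, the formal result of testing the equation for $\tilde\phi$ with $-\Delta\tilde\phi$. We may thus test the equation for $w$ with $-\Delta w$. Since $\mathbf u=-\PP(\Delta w\nabla\tilde\phi+\Delta\phi\nabla w)$, we obtain, in time-integrated form,
\[
\frac12\frac d{dt}\|\nabla w\|^2+\|\nabla\Delta w\|^2+\|\mathbf u\|^2\le-(\Delta\phi\nabla w,\mathbf u)+\big(\nabla(f(\tilde\phi)-f(\phi))-w\vv,\nabla\Delta w\big).
\]
By \eqref{sob},
\begin{gather*}
\|\Delta\phi\nabla w\|+\|w\vv\|\le C\|\phi\|_{H^3}\|\nabla w\|^{3/4}\|\nabla\Delta w\|^{1/4},\\
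\|\nabla(f(\tilde\phi)-f(\phi))\|\le C\big(1+\|\phi\|_{H^2}^2+\|\tilde\phi\|_{H^2}^2\big)\|\nabla w\|.
\end{gather*}
Young's inequality now gives Gronwall's inequality for $\|\nabla w\|^2$ with the integrable coefficient $C(1+\|\phi\|_{H^3}^{8/3}+\|\phi\|_{H^2}^4+\|\tilde\phi\|_{H^2}^4)$. Hence $w=0$, which proves Theorem \ref{t2}.

\section{Linearization about radial solutions}

In Sections 4--7 we work on $\R^3$, with functions that are even in each coordinate.

\subsection{The growth exponent}
Given constants $K_j$, let $\cB$ be the set of functions $\Phi=e^{-t\Delta^2}\Phi^0$ with $\Phi^0$ radial and $|\nabla^j\Phi^0|\le K_j|x|^{-j}$ for all $j\ge0$. This set is invariant under scaling. Since the kernel of $e^{-\Delta^2}$ is a Schwartz function,
\begin{equation}\label{Phi}
|\nabla^j\Phi(x,t)|\le C_j(|x|+t^{1/4})^{-j}\qquad(\Phi\in\cB).
\end{equation}
For radial $\Phi$ the field $\Delta\Phi\nabla\Phi$ is a gradient. The linearization at $\Phi$ of \eqref{eq}, with $f$ omitted, is therefore
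\begin{equation}\label{lin}
\psi_t+\Delta^2\psi=\cL_\Phi\psi:=\nabla\Phi\cdot\PP(\Delta\psi\nabla\Phi-\psi\nabla\Delta\Phi).
\end{equation}
Let $S_\Phi(t,s)$ be its solution operator on $L^2$, and put
\[
\|\psi\|_t=\sum_{j=0}^3t^{j/4}\|\nabla^j\psi\|.
\]
Then $\|\cL_\Phi\psi\|\le Ct^{-1}\|\psi\|_t$. Duhamel's formula and the singular Gronwall inequality give $\|S_\Phi(t,s)h\|_t\le C(t/(t-s))^{3/4}\|h\|$ for $s<t\le2s$. The quantity $\omega(\lambda)=\sup_{\cB}\|S_\Phi(\lambda s,s)\|$ is independent of $s$, locally bounded and submultiplicative. Hence
\[
a=\lim_{\lambda\to\infty}\frac{\log\omega(\lambda)}{\log\lambda}<\infty
\]
exists, $\omega(\lambda)\ge\lambda^a$, and for every $a'>a$
\begin{equation}\label{prop}
\|S_\Phi(t,s)h\|_t\le C_{a'}\Big(\frac ts\Big)^{a'}\Big(\frac t{t-s}\Big)^{3/4}\|h\|\qquad(0<s<t,\ \Phi\in\cB).
\end{equation}

The heart of the paper is the following statement, proved in Section 7.

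\begin{proposition}\label{growth}
The constants $K_j$ can be chosen so that $a\ge2$.
\end{proposition}

\subsection{The adjoint equation}
A dot denotes $-\partial_t$. The adjoint of \eqref{lin} is
\begin{equation}\label{adj}
\dot\zeta+\Delta^2\zeta=\Delta(\mathbf z\cdot\nabla\Phi)-\mathbf z\cdot\nabla\Delta\Phi,\qquad \mathbf z=\PP(\zeta\nabla\Phi).
\end{equation}
We take $\zeta=g(r,t)\mathcal Y$, where $r=|x|$ and $\mathcal Y=(x_1^2-x_2^2)/r^2$. Write
\[
\|g\|^2=\int_0^\infty g^2r^2\,dr,\qquad p=\partial_r\Phi,\qquad \Delta_k=\partial_r^2+\frac2r\partial_r-\frac{k(k+1)}{r^2}.
\]
Then $\dot p=\Delta_1^2p$. The radial component of $\mathbf z$ has the form $Z(r,t)\mathcal Y$. From $\Delta(x\cdot\mathbf z)=-x\cdot\operatorname{curl}\operatorname{curl}(\zeta\nabla\Phi)$ we get
\begin{equation}\label{Z}
Z''+\frac4rZ'-\frac4{r^2}Z=-\frac6{r^2}\,pg .
\end{equation}
The homogeneous solutions are $r$ and $r^{-4}$. So $V:=Z'$ equals $V[pg]$, where
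\begin{equation}\label{V}
V[h]=\frac65\int_r^\infty\frac{h}{s^2}\,ds-\frac{24}{5r^5}\int_0^rhs^3\,ds,\qquad\text{and}\qquad V-\frac Zr=-\frac6{r^5}\int_0^rpg\,s^3\,ds .
\end{equation}
The right side of \eqref{adj} is $(\Delta_2(pZ)-Z\Delta_1p)\mathcal Y$. Using \eqref{Z}, we reduce \eqref{adj} to
\begin{equation}\label{g}
\dot g+\Delta_2^2g=\Lambda(p,p)g,\qquad \Lambda(p,\tilde p)g:=2\Big(p'-\frac pr\Big)V[\tilde pg]-\frac6{r^2}\,p\tilde p\,g .
\end{equation}
By the Hardy and Cauchy-Schwarz inequalities, and since $p(0)=\tilde p(0)=0$,
\begin{equation}\label{hardy}
\|V[h]\|+\sup_r r^{3/2}|V[h]|\le C\|h/r\|,\qquad \|\Lambda(p,\tilde p)g\|\le C\|p'\|_{L^\infty}\|\tilde p'\|_{L^\infty}\|g\|.
\end{equation}

All backgrounds $\Phi$ and terminal data for \eqref{adj} used below are Schwartz functions. We need one smoothing estimate. Suppose that $\|\nabla^j\Phi\|_{L^\infty}\le K$ for $1\le j\le k+3$ and $0\le t\le2$, with $K\ge1$. For $j\le k$ the right side of \eqref{adj} maps $H^j$ to $H^{j-2}$ with norm at most $CK^2$. Gaining one derivative at a time by Duhamel's formula, we find
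\begin{equation}\label{smooth}
\sup_{t\le1}\|\zeta\|_{H^k}\le C_kK^{2k}\sup_{t\le2}\|\zeta\|.
\end{equation}
This yields bounds, polynomial in $K$, for any fixed number of derivatives of $g$, $V$ and $Z/r$ in $r$ and $t$.

\subsection{Shells and parameters}
If $\Psi(x,t)$ is a Schwartz solution of $\Psi_t+\Psi_{xxxx}=0$ on $\R$, then
\[
\Phi(r,t)=\frac{r_*}{r}\big(\Psi(r-r_*,t)-\Psi(-r-r_*,t)\big)
\]
is a radial Schwartz solution of $\Phi_t+\Delta^2\Phi=0$. We call it the \emph{shell} of radius $r_*$ and profile $\Psi$.

We use the parameters
\[
W=\beta^{n_1},\qquad R=\beta^{n_2},\qquad \nu=\beta^{n_3},\qquad \rho=\beta^{-n_4},\qquad 1\ll n_1\ll n_2\ll n_3\ll n_4\ll N.
\]
Each exponent is chosen large in terms of the preceding ones, and $\beta$ is chosen last. In Sections 5 and 6 and in the proof of Proposition \ref{growth}, $C$ is an absolute constant, also when it occurs as an exponent. Dependence on $N$ is marked by a subscript. A quantity is \emph{negligible} if it is $O(\beta^{-n})$ for every $n$.

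\section{The amplifier}

Fix a function $\chi$ with $\max\chi=1$, with Fourier transform supported in $[-1,1]$, and with $\chi(x)\simeq e^{-|x|^{1/2}}$. To obtain one, convolve $e^{-|x|^{1/2}}$ with a nonnegative band-limited kernel of size $O(e^{-c|x|^{2/3}})$; such kernels come from Gevrey bump functions. Let
\[
\Psi_A=\pm\beta\,e^{-t\partial_x^4}\big(\chi(x/W)\cos x\big).
\]
The \emph{amplifier} $\Phi_A$ is the shell of radius $R$ and profile $R\Psi_A/\sqrt6$. Put $p_A=\partial_r\Phi_A$ and $\varepsilon=\rho^{1/2}$. The subscript $o$ marks the old background and its adjoint solution.

\begin{lemma}\label{amp}
Let $g_o$ solve \eqref{g} with coefficient $p_o$ on $[0,t_*]$, where $t_*\ge\beta$. Assume that $\|p_o'\|_{L^\infty}\le\varepsilon$ and $\|g_o\|\le\varepsilon^{-8}$ on $[0,t_*]$. Assume also that there are constants with $G_*^2+Y_*^2=1$ such that
\begin{equation}\label{hyp}
\big|g_o-G_*r^2/R^2\big|+\big|V_o-\sqrt6\,Y_*/R\big|\le\varepsilon(1+r)^3\qquad(r\ge0,\ t\le\beta).
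\end{equation}
Let $g$ solve \eqref{g} with $p=p_o+p_A$ and $g(t_*)=g_o(t_*)$. Then, for either sign in $\Psi_A$,
\[
\sup_t\|g\|\ge\beta^{N/4}\sup_t\|g_o\|,\qquad \max_{r\le2R}|V(r,0)|\ge R^{-4}\sup_t\|g\|.
\]
\end{lemma}

\begin{proof}
{\bf Step 1. The profile.} Consider the Banach space of functions with spectrum in $[-1,1]$ and norm $\sup|h|/\chi$. Differentiation is bounded on it, being convolution with a kernel of size $O(e^{-c|x|^{2/3}})$. Moreover
\[
e^{-t\partial^4}\big(e^{ix}h(x/W)\big)=e^{ix}\big(e^{-t(i+\partial/W)^4}h\big)(x/W),\qquad (i+\partial/W)^4=1+O(1/W).
\]
Hence, with $\alpha=\beta e^{-t}\chi(x/W)$,
\begin{equation}\label{prof}
\begin{aligned}
&|\partial_x^j\Psi_A|\le C_j\beta e^{-t/2}\chi(x/W)&&(t\ge0),\\
&\partial_x^j\Psi_A=\pm\alpha\cos^{(j)}x+O(\alpha\beta/W)&&(t\le\beta).
\end{aligned}
\end{equation}
Let $I=[-2\beta W,2\beta W]$. Let $\theta$ be a smooth cutoff at scale $\beta W$, supported inside $I$ and equal to $1$ for $|x|\le\beta W$. Where $\theta\neq1$, the profile is negligible. Put $q=\theta\,\partial_x\Psi_A$. For $t\le\beta$ we have $|q^{(j)}|\le2\alpha$ for $j\le4$, the difference $\dot q-q''''$ is negligible, and
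\begin{equation}\label{sine}
q''+q,\quad \dot q-q,\quad q^2+q'^2-\alpha^2,\quad \alpha'\quad\text{are }O(\beta^C/W)\text{ in }C^4 .
\end{equation}

The difference $\eta=g-g_o$ vanishes at $t_*$ and satisfies
\begin{equation}\label{eta}
\dot\eta+\Delta_2^2\eta=\Lambda(p,p)\eta+\big(\Lambda(p,p)-\Lambda(p_o,p_o)\big)g_o .
\end{equation}
Let $t_1=(\log\beta)^2$. For $t\ge t_1$, \eqref{hardy} and \eqref{prof} give $\|\Lambda(p,p)\|\le\frac14$, and hence $\|\eta(t)\|\le R^C\varepsilon^{-8}e^{-t/2}$. This is negligible. From now on $t\le t_1$.

{\bf Step 2. Reduction to one dimension.} Let $x=r-R$ and $A=\partial_r^2-6/r^2$, so that $r\Delta_2\eta=A(r\eta)$. Write $|\cdot|_2$ for the norm of $L^2((0,\infty),dr)$. Define
\[
u=\frac{r\eta}R,\qquad G=G_*+u,\qquad y=-\int_{-\infty}^xqG\,dx+\frac15\int_\R qG\,dx,\qquad Y=Y_*+y .
\]
Thus $Y'=-qG$. The right side of \eqref{eta} is the sum of
\[
\Lambda(p_A,p_A)g+2(p_A'-p_A/r)V_o
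\]
and of $\Lambda(p_o,p_o)\eta+\Lambda(p_o,p_A)g+\Lambda(p_A,p_o)\eta-6r^{-2}p_Ap_og_o$. By \eqref{hardy}, \eqref{hyp} and the decay of $p_A$, the second group has norm at most $\varepsilon R^C(1+|u|_2)$. The first group is negligible, relative to $1+|u|_2$, for $x\notin I$. On $I$ we have
\[
r=R\big(1+O(W^2/R)\big),\qquad p_A=\frac R{\sqrt6}\big(q+O(W^2/R)\big),\qquad g=G+O(W^2/R)(1+|u|),
\]
and the formula for $p_A$ may be differentiated. Inserting these in \eqref{V} and \eqref{eta} gives
\begin{gather}
V=\frac{\sqrt6}R\Big(Y+O\big(W^CR^{-1}(1+|u|_2)\big)\Big)\quad\text{on }I,\label{VY}\\
\dot u+A^2u=2q'Y-q^2G+\mathcal R,\qquad |\mathcal R|_2\le W^CR^{-1}(1+|u|_2).\label{u}
\end{gather}
Set
\[
\cN=|u|_2^2+\|y\|_{L^2(I)}^2,\qquad \cE=\beta W+\cN+|Au|_2^2 .
\]
Then $\|G\|_{H^2(I)}^2+\|Y\|_{L^2(I)}^2\le C\cE$. On $I$, the operator $A^2-\partial^4$ has order two and coefficients $O(R^{-2})$. Let
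\[
B=qG'''-q'G''+q''G'-q'''G,\qquad\text{so that}\qquad B'=qG''''-q''''G .
\]
Up to remainders, \eqref{u} gives $(qG)^{\displaystyle\cdot}=(q^2Y-B)'$. We therefore obtain on $I$ the local system
\begin{equation}\label{loc}
\dot G=-G''''+2q'Y-q^2G+\mathcal R_1,\qquad \dot Y=B-q^2Y+\mathcal R_2,
\end{equation}
where $\|\mathcal R_i\|_{L^2(I)}\le W^CR^{-1}\cE^{1/2}$. We choose $n_1,n_2$ so that all errors of the form $(\beta^C/W+W^C/R)\cE$ below are at most $\delta\cE$, where $\delta=\beta^{-4}$.

{\bf Step 3. An upper bound.} Testing \eqref{u} with $u$ and the second equation of \eqref{loc} with $y$ gives
\[
\tfrac12\dot\cN+|Au|_2^2=\int_Iu(2q'Y-q^2G)+\int_Iy(B-q^2Y)+O(W^CR^{-1}\cE).
\]
Since $y'=-qG$ and $q$ is supported inside $I$, integration by parts yields
\[
\int_IyB=\int_I\Big(-q^2G'^2+\tfrac12(q^2)''G^2-2q'yu''+qq''Gu-q'''y(u+G)\Big).
\]
We absorb the term containing $u''$ by Young's inequality and conclude that
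\begin{equation}\label{upper}
\dot\cN+|Au|_2^2\le C\int_I(\alpha+\alpha^2)(1+u^2+y^2)\,dx+\delta(\beta W+\cN).
\end{equation}

{\bf Step 4. The Chetaev functional.} Let $\tilde B=q'(G'''-G')+q(G''-G)$. Suppose for a moment that the quantities in \eqref{sine} and the remainders in \eqref{loc} vanish. Then
\[
\tilde B'=q'(G''''-G),\qquad q'B-q\tilde B=\alpha^2(G-G''),\qquad -2q'q^2YG=qq'(Y^2)',
\]
and \eqref{loc} gives the pointwise identity
\begin{equation}\label{key}
(q'YG)^{\displaystyle\cdot}=\alpha^2\big(Y^2+G^2+G'^2\big)+\big(qq'Y^2-Y\tilde B-\alpha^2GG'\big)' .
\end{equation}
In the actual situation \eqref{key} has additional terms. Each contains $\mathcal R_1$, $\mathcal R_2$ or a coefficient from \eqref{sine}, and at most three derivatives fall on $G$. Let $0\le w\le1$ be a weight supported in $I$, with $|w'|+|w''|\le C_N/W$, and put
\[
J=\int w\,q'YG\,dx,\qquad D=\int w\,\alpha^2(Y^2+G^2)\,dx .
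\]
Multiply \eqref{key} by $w$ and integrate. In the error terms, remove $G'''$ by one integration by parts, using $Y'=-qG$. This gives
\begin{equation}\label{J}
\dot J\ge D+\int\dot w\,q'YG\,dx-\delta\cE .
\end{equation}

Let $\alpha_0\in(0,1)$ be a small absolute constant and $t_0=\log(\beta/\alpha_0)$. We take
\[
w=\theta\Big(\frac\alpha{\alpha+2N}\Big)^N\quad(t\le t_0),\qquad w(\cdot,t)=w(\cdot,t_0)\quad(t\ge t_0).
\]
For $t<t_0$ we have $\dot w=Nw-Nw\alpha/(\alpha+2N)$. Since $|q'YG|\le\alpha(Y^2+G^2)$, it follows that
\begin{equation}\label{J2}
\dot J\ge NJ+\tfrac12D-\delta\cE\qquad(t<t_0).
\end{equation}

{\bf Step 5. Growth.} At time $t_1$ both $\cN$ and $J$ are negligible. On $[t_0,t_1]$ we have $\alpha\le\beta e^{-t}\le\alpha_0$, so \eqref{upper} gives
\[
\cN(t)+\int_t^{t_1}|Au|_2^2\,d\tau\le C(\beta e^{-t}+\beta^{-2})W .
\]
If $\alpha_0$ is small, this and $G_*^2+Y_*^2=1$ imply $\int_{|x|\le W}(Y^2+G^2)\ge W/2$ for $t_0\le t\le t_0+1$. Integrating \eqref{J} over $[t_0,t_1]$, where $\dot w=0$, we get $J(t_0)\ge c_NW$ with $c_N>0$.

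For $t<t_0$, the weight $w$ is bounded below on $\{\alpha\ge1\}$ in terms of $N$ alone. So \eqref{upper} gives
\[
\dot\cN+|Au|_2^2\le C\cN+C_ND+C\beta^2W .
\]
Let $\mathcal F=J-\lambda\cN$, where $\lambda$ is $\beta^{-3}$ or $2\beta^{-3}$. Since $N\ge C+1$, $\delta\le\lambda$ and $\lambda C_N\le\frac12$, the last inequality and \eqref{J2} give
\[
\dot{\mathcal F}\ge N\mathcal F-CW/\beta,\qquad \mathcal F(t_0)\ge\tfrac12c_NW .
\]
Thus $\mathcal F$ is positive and increases as $t$ decreases. In particular
\[
J_0:=J(0)\ge\tfrac14c_NWe^{Nt_0}\ge\beta^N .
\]
For $t\le t_0$, the two choices of $\lambda$ give $\beta^{-3}\cN(t)\le J(t)-\beta^{-3}\cN(t)\le J_0$. Hence $\cN\le\beta^3J_0$ on $[0,t_1]$, and
\[
\sup_t\|g\|\le R^2J_0^{1/2}.
\]
On the other hand, at $t=0$,
\[
J_0\le2\beta\|Y\|_{L^2(I)}\|G\|_{L^2(I)}\le C\beta^{5/2}J_0^{1/2}\|Y\|_{L^2(I)} .
\]
So $\max_I|Y|\ge J_0^{1/2}/W$. By \eqref{VY}, $|V(r,0)|\ge R^{-2}J_0^{1/2}$ at some point with $r-R\in I$. This proves the second assertion. By \eqref{hardy}, it also gives $\|g(0)\|\ge R^{-C}\beta^{N/2}\ge\beta^{N/4}\varepsilon^{-8}$, which proves the first.
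\end{proof}

\section{The emitter}

The amplifier makes $V$ large somewhere, but the next scale will only feel its value at the origin. A weak shell of high frequency prevents that value from being too small.

Fix a real function $\Psi^0\ne0$ whose Fourier transform belongs to $C_c^\infty(\{1<|\xi|<2\})$. Let
\[
\Psi_E(x,t)=\pm\nu^{-1}\big(e^{-\nu^4t\partial^4}\Psi^0\big)(\nu x).
\]
An \emph{emitter} $\Phi_E$ is a shell with profile $\Psi_E$ and radius $r_1\in[R/2,2R]$. Put $p_E=\partial_r\Phi_E$.

\begin{lemma}\label{emit}
Suppose that $\|\nabla^j\Phi_o\|_{L^\infty}\le C_jR^2$ for all $j\ge1$ and $t\ge0$, and that these derivatives are negligible for $r\le R/2$. Let $g_o$ solve \eqref{g} with coefficient $p_o$ on $[0,t_*]$, where $t_*\ge2$, and assume that
\[
\sup_t\|g_o\|=1,\qquad \max_{r\le2R}|V_o(r,0)|\ge R^{-4}.
\]
Then there is $r_1\in[R/2,2R]$ such that, for either sign in $\Psi_E$, the solution $g$ with $p=p_o+p_E$ and $g(t_*)=g_o(t_*)$ satisfies
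\[
\sup_t\|g-g_o\|\le\tfrac12,\qquad |V(0,0)-V_o(0,0)|\ge2\nu^{-6}.
\]
\end{lemma}

\begin{proof}
{\bf Step 1. The radius.} At $t=0$ let $\Theta=3V_o+Z_o/r$. Since $(r^{1/3}Z_o)'=\frac13r^{1/3}\Theta$, we have $|Z_o/r|\le\frac14\max_{[0,r]}|\Theta|$. Hence $\max_{[0,2R]}|\Theta|\ge2R^{-4}$. By \eqref{V}, $\Theta$ is constant on $[0,R/2]$ up to a negligible error. So we can choose $r_1\in[R/2,2R]$ with $|\Theta(r_1)|\ge R^{-4}$.

{\bf Step 2. The response.} Now let $x=r-r_1$, $q=\partial_x\Psi_E$ and $\eta=g-g_o$. For all $j\in\mathbb Z$ and $n\ge0$,
\[
|\partial_x^jq|\le C_{j,n}\nu^je^{-\nu^4t/2}(1+\nu|x|)^{-n}.
\]
For $r\ge R/8$, the difference $p_E-q$ obeys these bounds for $j\ge0$ with an extra factor $\nu^{-1}$. For $r\le R/4$ the emitter is negligible. We write $X\lesssim\nu^k$ for $|X|\le R^C\nu^ke^{-\nu^4t/4}$.

By \eqref{hardy}, $\|\Lambda(p,p)\|\le R^C(1+\nu^2e^{-\nu^4t})$. For $t\ge1$, \eqref{eta} therefore gives $\|\eta\|\le e^{-\nu^4t/3}$. For $t\le1$, the functions $g_o$, $V_o$ and $Z_o/r$ have derivatives bounded by $R^C$, by \eqref{smooth}. Also $V[p_Eg_o]\lesssim\nu^{-1}$ pointwise and $\|V[p_Eg_o]\|\lesssim\nu^{-1/2}$. Let $v_1=V_o(r_1,0)$, and let $\vartheta$ be a smooth cutoff equal to $0$ for $r\le R/8$ and to $1$ for $r\ge R/4$. The source in \eqref{eta} then satisfies
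\[
\big\|\big(\Lambda(p,p)-\Lambda(p_o,p_o)\big)g_o-2v_1\vartheta q'\big\|\lesssim\nu^{-1/2}.
\]
The function $\eta_1=v_1\partial_x^{-3}q$ solves $\dot\eta_1+\eta_1''''=2v_1q'$. Hence $\vartheta\eta_1$ solves \eqref{eta} up to a residual of norm $\lesssim\nu^{-1/2}$. Integration in time gains a factor $\nu^{-4}$, so
\begin{equation}\label{resp}
\|\eta\|\lesssim\nu^{-7/2},\qquad \|\eta-\vartheta\eta_1\|\lesssim\nu^{-9/2}.
\end{equation}
This proves the first assertion.

{\bf Step 3. An identity at the origin.} Let $M(t)=\int_0^\infty\vartheta\,pg\,r^{-2}dr$. For $t\le1$, $p$ is negligible on $\{r\le R/4\}$, and $g$ obeys polynomial bounds by \eqref{smooth}. So $V(0,t)=\frac65M(t)$ up to a negligible error, and derivatives of $\vartheta$ contribute only negligible terms below. Define
\[
\mathcal Dp=r^{-2}\Delta_1^2p-r^2\Delta_2^2(r^{-4}p)=16r^{-3}p'''+\sum_{j=0}^2c_jr^{j-6}p^{(j)} ,
\]
where the $c_j$ are absolute constants. By \eqref{g},
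\[
r^{-2}p\,\Lambda(p,p)g=(p^2/r^2)'V-6r^{-4}p^3g .
\]
Integrating by parts and using \eqref{Z}, we obtain, up to negligible terms,
\begin{equation}\label{M}
\dot M=\int\vartheta\Big(g\,\mathcal Dp+4r^{-3}p^2H\Big)dr,\qquad H:=V-Z/r .
\end{equation}

Subtract the same identity for the old solution. The integrand of $\dot M-\dot M_o$ is $\vartheta$ times
\[
g_o\mathcal Dp_E+\eta\,\mathcal Dp_o+\eta\,\mathcal Dp_E+4r^{-3}\big(2p_op_EH_o+p^2(H-H_o)+p_E^2H_o\big).
\]
We estimate the six integrals.
\begin{itemize}
\item In the first and fourth, move all derivatives off $\Phi_E$. Since $\int|\Phi_E|\,dr\lesssim\nu^{-2}$, both are $\lesssim\nu^{-2}$.
\item The second is $\lesssim\nu^{-7/2}$ by \eqref{resp}.
\item For the fifth, \eqref{V} gives $H-H_o=-6r^{-5}\int_0^r(p_Eg_o+p\eta)s^3ds$. After one integration by parts in the term with $p_E=\Phi_E'$, the contribution is $\lesssim\nu^{-2}$.
\item By \eqref{resp}, the third equals $16r_1^{-3}\int\eta_1q'''dx=-16r_1^{-3}v_1\int q^2dx$, up to an error $\lesssim\nu^{-2}$.
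\item The sixth equals $4r_1^{-3}H_o(r_1,0)\int q^2dx$, up to an error $\lesssim\nu^{-2}$.
\end{itemize}
Now $-16v_1+4H_o(r_1,0)=-4\Theta(r_1)$, and $\int_0^\infty\!\int q^2\,dx\,dt=c\nu^{-5}$ with an absolute $c>0$. Integrating over $0\le t\le1$, we find
\[
M(0)-M_o(0)=-4c\,r_1^{-3}\Theta(r_1)\nu^{-5}+O(R^C\nu^{-6}).
\]
Since $|\Theta(r_1)|\ge R^{-4}$ and $n_3\gg n_2$, the second assertion follows.
\end{proof}

\section{Linear instability}

\begin{proof}[Proof of Proposition \ref{growth}]
{\bf Step 1. The inductive statement.} We construct backgrounds with initial values
\begin{equation}\label{sum}
\Phi_n(x,0)=\sum_{k=1}^n\varphi_k(\rho^{n-k}x),
\end{equation}
where each $\varphi_k$ is the initial value of an amplifier, possibly plus that of an emitter. With them we construct nonzero solutions $g_n$ of \eqref{g} on $[0,T_n]$, $T_n=2\rho^{-4n}$, such that
\begin{equation}\label{ind}
\sup_t\|g_n\|\ge\rho^{-8n}\|g_n(T_n)\|,\qquad |c_n|+|V_n(0,0)|\ge\nu^{-7}\sup_t\|g_n\|.
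\end{equation}
Here $c_n=\frac12g_n''(0,0)$. For $n=0$ take $\Phi_0=0$ and any fixed solution on $[0,2]$ with $c_0\ne0$.

{\bf Step 2. Passing to the next scale.} Assume \eqref{ind}, and normalize so that $\sup_t\|g_n\|=1$. Summing a geometric series in \eqref{sum} gives $\|\nabla^j\Phi_n\|_{L^\infty}\le C_j\nu^jR^2$ for $j\ge1$, uniformly in $n$. By \eqref{smooth} and Taylor's formula, for $t\le1$,
\[
|g_n-c_nr^2|\le\nu^C(r^3+tr^2),\qquad |V_n-V_n(0,0)|\le\nu^C(r+t).
\]
Rescale by setting
\[
\Phi_o=\Phi_n(\rho x,\rho^4t),\qquad g_o=\lambda\rho^{-2}g_n(\rho r,\rho^4t),\qquad\text{so that}\quad V_o=\lambda V_n(\rho r,\rho^4t).
\]
Choose $\lambda>0$ so that $G_*=\lambda R^2c_n$ and $Y_*=\lambda RV_n(0,0)/\sqrt6$ satisfy $G_*^2+Y_*^2=1$. By \eqref{ind}, $\lambda\le\nu^7$. Consequently
\[
\|p_o'\|_{L^\infty}\le\nu^C\rho^2,\qquad \|g_o\|\le\nu^7\rho^{-7/2},
\]
and the left side of \eqref{hyp} is at most $\nu^C\rho(1+r)^3$. Since $n_4\gg n_3$, Lemma \ref{amp} applies with $t_*=T_{n+1}$.

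After the amplifier is added, the background and the normalized adjoint solution satisfy the hypotheses of Lemma \ref{emit}. Indeed, the new amplifier is negligible on $\{r\le R/2\}$. The older shells are negligible on $\{r\le R/(4\rho)\}$, and the bounds for their derivatives sum geometrically. By that lemma, $|V(0,0)|\ge\nu^{-6}$ holds either without an emitter or with one. We make that choice. In either case the supremum of the normalized $\|g\|$ lies in $[\frac12,\frac32]$. Since $\frac12\beta^{N/4}\ge\rho^{-8}$, we obtain \eqref{ind} for $n+1$.

{\bf Step 3. Conclusion.} The $\varphi_k$ lie in a fixed bounded subset of the Schwartz space. Hence \eqref{sum} satisfies $|\nabla^j\Phi_n(x,0)|\le K_j|x|^{-j}$ for $j\ge1$, uniformly in $n$. The value of each shell at the origin is at most $1$ in modulus, and its sign is at our disposal. We choose the signs so that the running sum of these values stays in $[-1,1]$. Then the bound also holds for $j=0$, and all the $\Phi_n$ belong to one class $\cB$.

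By \eqref{hardy}, $\sup_{t\le1}\|g_n\|\le e^{\nu^C}\|g_n(1)\|$. So \eqref{ind} and duality provide $s\in[1,T_n]$ with
\[
\|S_{\Phi_n}(T_n,s)\|\ge\tfrac14e^{-\nu^C}T_n^2 .
\]
Letting $n\to\infty$ with $\beta$ fixed, and comparing with the definition of $a$, we get $a\ge2$.
\end{proof}

We fix this class $\cB$. The next lemma selects a background on which the maximal growth rate is almost attained.

\begin{lemma}\label{anc}
Let $b=a-\frac1{16}$. There are $\Phi\in\cB$ and a solution $\psi$ of \eqref{lin} on $(0,1]$ such that, for small $t>0$,
\begin{equation}\label{psi}
\|\psi(t)\|_t\le Ct^b,\qquad \|\psi(t)\|\ge ct^{a+1/16}\quad\text{with }c>0.
\end{equation}
\end{lemma}

\begin{proof}
Since $\omega(n)\ge n^a$, there are backgrounds in $\cB$ and solutions $\psi_n$ on $[1,n]$ with $\|\psi_n(1)\|=1$ and $\|\psi_n(n)\|\ge n^a/2$. Let $t_n$ maximize $t^{-b}\|\psi_n(t)\|$. The maximum tends to infinity, so $t_n\to\infty$. After rescaling $t_n$ to $1$ and normalizing,
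\[
\|\psi_n(1)\|=1,\qquad \|\psi_n(t)\|\le t^b\quad(1/t_n\le t\le1).
\]
By \eqref{prop}, $\|\psi_n(t)\|_t\le Ct^b$ for $t\ge2/t_n$.

Along a subsequence the backgrounds converge to some $\Phi\in\cB$. By \eqref{Phi}, their spatial derivatives converge uniformly on $\R^3$, locally uniformly in $t>0$. By the equation and the Arzel\`a-Ascoli theorem, we may also assume that $\psi_n\to\psi$ in $C_{\rm loc}((0,1];H^2_{\rm loc})$. The coefficients of \eqref{lin} decay uniformly at infinity, so its right sides converge strongly in $L^2(\R^3)$. Thus $\psi$ solves \eqref{lin} and obeys the upper bound.

If $\psi\equiv0$, Duhamel's formula on $[\frac12,1]$ would give $1=\|\psi_n(1)\|\le2^{-b}+o(1)$, which is false. So $\psi(t')\ne0$ for some $t'$. Applying \eqref{prop} with $a'=a+\frac1{16}$ to $\psi(t')=S_\Phi(t',t)\psi(t)$ gives the lower bound.
\end{proof}

\section{Non-uniqueness in 3D}

We now prove Theorem \ref{t3}. Move the origin to $x_0$. We use functions that are even in each coordinate and periodic with cell $\Omega$. They are then even about the faces of $\Omega$, so they satisfy \eqref{bc}. All operations below preserve this symmetry.

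Choose $r_0$ so that the closed ball $B_{5r_0}$ lies inside $\Omega$. Let $\xi$ be a smooth radial cutoff, equal to $1$ on $B_{2r_0}$ and supported in $B_{3r_0}$. With $\Phi$ and $\psi$ from Lemma \ref{anc}, set
\[
\phi^0=m+U^0,\qquad U^0=\xi(x/\sigma)\Phi^0,\qquad 0<\sigma\le\tfrac13 .
\]
The pointwise bounds in Theorem \ref{t3} hold because $\Phi\in\cB$. A dyadic decomposition gives $\|U^0\|_{H^s}\le C_s\sigma^{3/2-s}$ for $0\le s<3/2$.

{\bf Step 1. A radial approximate solution.} On $\R^3$ solve
\[
U_t+\Delta^2U=\Delta\big(f(m+U)-f(m)\big),\qquad U(0)=U^0 .
\]
For each $n$ there is $\tau_0\in(0,1]$, independent of $\sigma$, and a radial solution on $[0,\tau_0]$ such that, for $0\le j\le3$,
\begin{equation}\label{U}
\begin{gathered}
t^{j/4}|\nabla^jU|\le C_n\big(1+t^{-1/4}\operatorname{dist}(x,B_{r_0})\big)^{-n},\\
t^{j/4}\big|\nabla^j(U-e^{-t\Delta^2}U^0)\big|\le Ct^{1/2},\qquad \|U\|_t\le C\sigma^{3/2}.
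\end{gathered}
\end{equation}
Indeed, apply the contraction principle in the norm defined by the first line. The weight is respected because the heat kernel is a Schwartz function. In the Duhamel integral, put all derivatives on the kernel for $s<t/2$, and put $\Delta$ on the nonlinearity for $s>t/2$. This gains a factor $t^{1/2}$, both in that norm and in $L^2$, and \eqref{U} follows.

The function $\phi_a=m+\xi U$ is radial, so $\Delta\phi_a\nabla\phi_a$ is the gradient of a function supported in $B_{3r_0}$. Its velocity on the torus is therefore zero. The residual $\mathcal R_a=\cG(\phi_a)-\partial_t\phi_a-\Delta^2\phi_a$ comes only from the cutoff, and by \eqref{U}
\[
\|\mathcal R_a\|\le C_nt^{-1}\min(t^{n/4},\sigma^{3/2})\le C_n\sigma^{3/4}t^{n/8-1}.
\]

{\bf Step 2. One exact solution.} For $\phi=\phi_a+w$, equation \eqref{eq} reads
\begin{equation}\label{w}
w_t+\Delta^2w=\tilde\cL w+\cQ(w)+\mathcal R_a .
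\end{equation}
Here $\tilde\cL w=\cL_{\phi_a}w+\Delta(f'(\phi_a)w)$, with the periodic projection in $\cL_{\phi_a}$, and $\cQ$ collects the quadratic and cubic terms. We have $\|\tilde\cL w\|\le Ct^{-1}\|w\|_t$, with $C$ independent of $n$ and $\sigma$. Since $\|w\|_{L^\infty}+t^{1/4}\|\nabla w\|_{L^\infty}\le Ct^{-3/8}\|w\|_t$,
\begin{equation}\label{Q}
\|\cQ(w)-\cQ(\tilde w)\|\le Ct^{-11/8}\big(\|w\|_t+\|\tilde w\|_t\big)\|w-\tilde w\|_t
\end{equation}
whenever $\|w\|_t,\|\tilde w\|_t\le t^{3/8}$.

The number $\int_0^1(1-s)^{-3/4}s^{k-1}ds$ tends to $0$ as $k\to\infty$. So for a large fixed $k$, with $n=8k$ and $\sigma$ small, the Duhamel map of \eqref{w} is a contraction in the norm $\sup_{t\le\tau_0}t^{-k}\|w\|_t$. We obtain a solution $\phi^*=\phi_a+w_*$ with $\|w_*\|_t\le C\sigma^{3/4}t^k$.

As $\sigma\to0$, $\phi^*(\tau_0)\to m$ in $H^3$. We fix $\sigma$ so small that $\|U^0\|_{H^{s_0}}<\epsilon$ and, by Lemma \ref{l21}, $\phi^*$ exists up to time $T$. If $m^2>1/3$, we also require that $\phi^*(\tau_0)$ lie in the open ball of global existence given by that lemma. From now on constants may depend on $\sigma$.

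{\bf Step 3. Transfer from $\R^3$ to the torus.} Let $\xi_1$ be a smooth cutoff, even in each coordinate, equal to $1$ on $\Omega$ and supported within distance $r_0$ of $\Omega$. Let $\Pi h$ be the periodization of $\xi_1h$. Then $\Pi h=h$ on $B_{3r_0}$, and $\Pi(e\mathbf 1_\Omega)=e$ for periodic $e$. We claim that
\begin{equation}\label{K}
(\partial_t+\Delta^2-\tilde\cL)\Pi h=\Pi(\partial_t+\Delta^2-\cL_\Phi)h+\mathcal Kh,\qquad \|\mathcal Kh\|\le Ct^{-3/4}\|h\|_t .
\end{equation}
The operator $\mathcal K$ has four parts.
\begin{itemize}
\item The commutator $[\Delta^2,\Pi]$ has order three.
\item The term $\Delta(f'(\phi_a)\Pi h)$ has norm at most $Ct^{-1/2}\|h\|_t$.
\item The function $\Phi^0-U^0$ is smooth with bounded derivatives. By \eqref{U}, $\|\nabla^j(\Phi-\xi U)\|_{L^\infty}\le Ct^{(1-j)/4}$ for $j=1,3$. So replacing $\Phi$ by $\xi U$ in $\cL_\Phi$ costs at most $Ct^{-3/4}\|h\|_t$.
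\item It remains to exchange the two projections. They act on a field supported in $B_{3r_0}$ of norm at most $Ct^{-3/4}\|h\|_t$, and they are evaluated in $B_{3r_0}$. There their difference has a smooth kernel, so it maps $L^2$ to $L^\infty$. The result is multiplied by $\nabla(\xi U)$, which is bounded in $L^2$ by \eqref{Phi} and the preceding item.
\end{itemize}
This proves \eqref{K}.

{\bf Step 4. A family of solutions.} For $|\kappa|\le1$ consider the following equation on $\R^3$:
\begin{equation}\label{fix}
h(t)=\kappa\psi(t)+\int_0^tS_\Phi(t,s)\Big[\big(\cQ(w_*+\Pi h)-\cQ(w_*)-\mathcal Kh\big)\mathbf 1_\Omega\Big](s)\,ds .
\end{equation}
By \eqref{Q} and \eqref{K}, on the set $\|h\|_t\le t^{5/8}$ and for small $t$, the bracket is Lipschitz from $\|\cdot\|_t$ to $L^2$ with constant $Ct^{-3/4}$. It vanishes at $h=0$. Take $a'=a+\frac1{16}$ in \eqref{prop}. Since $b+\frac14=a+\frac3{16}>a'$,
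\[
\int_0^t\Big(\frac ts\Big)^{a'}\Big(\frac t{t-s}\Big)^{3/4}s^{b-3/4}\,ds\le Ct^{b+1/4}.
\]
As $b>5/8$, the right side of \eqref{fix} is a contraction in the norm $\sup_{t\le\tau_1}t^{-b}\|h\|_t$ for small $\tau_1$. Its fixed point satisfies
\begin{equation}\label{h}
\|h^\kappa\|_t\le C|\kappa|t^b,\qquad \|h^\kappa-\kappa\psi\|_t\le Ct^{a+3/16}.
\end{equation}
By \eqref{K} and \eqref{w}, the function $\phi^\kappa=\phi^*+\Pi h^\kappa$ solves \eqref{eq} on $(0,\tau_1]$.

By Lemma \ref{l21}, $\phi^\kappa$ is smooth for $t>0$. By continuous dependence it exists up to time $T$ for small $|\kappa|$, and for all time if $m^2>1/3$. We rescale $\kappa$ so that this range is $[-1,1]$.

As $t\to0$, $\phi^\kappa-\phi_a\to0$ in $H^3$. By \eqref{U} and interpolation, $\phi_a$ is bounded and $\phi_a(t)\to\phi^0$ in $H^s$ for every $s<3/2$. So the energy equality holds from $t=0$. It gives $\vv,\nabla\mu\in L^2L^2$, and then $\phi^\kappa\in L^2H^3$ because $\phi^\kappa$ is bounded. Thus each $\phi^\kappa$ is a weak solution with property (1).

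{\bf Step 5. The solutions are distinct.} On the support of $1-\xi$ we have $|\nabla\Phi|\le C$. Hence
\[
\big\|(\partial_t+\Delta^2)\big((1-\xi)\psi\big)\big\|\le Ct^{-3/4}\|\psi\|_t,\qquad\text{and so}\qquad \|(1-\xi)\psi\|\le Ct^{a+3/16}.
\]
With \eqref{psi}, this gives $\|\psi\|_{L^2(B_{3r_0})}\ge\frac c2t^{a+1/16}$ for small $t$. By \eqref{h}, with new constants $c,C>0$,
\[
\|\phi^\kappa(t)-\phi^{\kappa'}(t)\|\ge c|\kappa-\kappa'|\,t^{a+1/16}-Ct^{a+3/16}.
\]
If $\kappa\neq\kappa'$, the right side is positive for all small $t>0$. This completes the proof of Theorem \ref{t3}.

\section{Conclusion}

In a 3D box, the Cahn-Hilliard-Hele-Shaw system is locally well posed in $H^{3/2}$, and uniqueness fails in every $H^s$ with $1\le s<3/2$. The energy equality, boundedness and smoothness for positive time do not restore uniqueness, even for data close to a stable constant. This contrasts with 2D, where finite energy suffices. Whether smooth 3D data always give global smooth solutions remains open. We also do not know whether the data with more than one solution are dense in the energy space.

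\end{document}
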